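\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}

\newcommand{\x}{\times}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Supp}{\mathrm{Supp}\,}
\newcommand{\gr}{\mathrm{graph}\,}
\newcommand{\est}{e_{\mathrm{st}}}

\numberwithin{equation}{section}

\begin{document}
\title[A converse to the energy--capacity inequality]{Stable displaceability and a converse to the energy--capacity inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The displacement energy of a set bounds its symplectic homology capacity from above. We prove the reverse inequality, up to a universal constant, when displacement is understood stably and homology is replaced by stable homotopy. The result holds for every compact subset of $\R^{2n}$, of $T^*T^n$, or of a linear symplectic torus. In particular, such a set is stably displaceable exactly when its capacity is finite. We prove the same for the problem of moving the zero section of any cotangent bundle off a compact set.
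\end{abstract}

\maketitle

\section{Main result}

Let $(M,\om)$ be a symplectic manifold and let $X_0,X_1\subset M$ be compact. Writing $\phi_F$ for the time one map of a Hamiltonian $F$ and $\|F\|$ for its Hofer norm, we set
$$
e(X_0,X_1):=\inf\{\|F\|\,|\,F\in C_c^\infty([0,1]\x M),\ \phi_F(X_0)\cap X_1=\emptyset\}\in[0,\infty].
$$
This quantity can be infinite for reasons of topology or volume, and one often replaces it by its stable version
$$
\est(X_0,X_1):=\inf_Y\, e(X_0\x Y,X_1\x Y)\leq e(X_0,X_1).
$$
Here $Y$ runs over closed connected manifolds of positive dimension, regarded as zero sections, and the energy is measured in $M\x T^*Y$. The {\em displacement energy} and the {\em stable displacement energy} of a compact set $K$ are $e(K)=e(K,K)$ and $\est(K)=\est(K,K)$.

Kang \cite{Kan} showed that for a Liouville domain $W$ displaceable in its completion, every class in filtered symplectic homology dies once the action threshold is raised by more than $e(W)$, so that $\SH(W)=0$; see also \cite{CO}. This is the Floer theoretic form of the energy--capacity inequality of Hofer \cite{Hof} and Viterbo \cite{Vit2}. Stable versions, with $Y=S^1$, are proved in \cite{Sch,GS,DG}. These results turn a displacement into algebraic information. Our aim is to start from the algebraic information and produce a displacement.

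We call $M$ {\em flat} if it is the quotient of a symplectic vector space by a discrete group of translations. Examples are $\R^{2n}$, $T^*T^n$ and all linear symplectic tori. On a flat manifold, generating functions assign to each Hamiltonian $H$ the spectral number $c(H)$ of the fundamental class, and
$$
c(K):=\inf_{U}\ \sup\{c(H)\,|\,H\in C_c^\infty([0,1]\x U)\}\in[0,\infty],
$$
where $U$ runs over the open neighborhoods of $K$. With ordinary homology this is Viterbo's capacity \cite{Vit2}, which Hermann \cite{Her} identified with the symplectic homology capacity for domains of restricted contact type in $\R^{2n}$. We write $c_\Z$ for the version with integer coefficients and reserve the letter $c$ for the same construction in {\em stable homotopy}. One has $c_\Z\leq c$. The precise definitions are in Section \ref{sec:gf}.\\[-1.5ex]

\noindent\textbf{Theorem A.}
{\em For every compact subset $K$ of a flat symplectic manifold,
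$$
c(K)\leq\est(K)\leq 46\,c(K).
$$
For the upper bound it suffices to use the manifolds $Y=S^1\x S^m$, $m\geq1$.}\\[-1.5ex]

The main point is the upper bound. It requires no regularity or convexity of $K$, and the constant does not depend on the dimension. The closest earlier upper bounds known to us concern convex bodies, and they need no stabilization: Gluskin and Ostrover \cite{GO} bound $e$ by a universal multiple of the capacity for centrally symmetric bodies, and Abbondandolo, Edtmair and Kang \cite{AEK} prove that the two are equal for convex bodies in $\R^4$.

On $T^*T^n$ and on tori the mere finiteness of $\est(K)$ is already a question. Entov and Polterovich \cite{EP} proved that heavy sets are not stably displaceable. Condition (iv) below expresses the failure of heaviness for the invariant $c$, so the next statement is a converse to the stable homotopy form of their criterion.\\[-1.5ex]

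\noindent\textbf{Corollary A1.}
{\em For a compact subset $K$ of a flat symplectic manifold $M$ the following are equivalent.
\begin{itemize}
\item[(i)] $K\x T^k$ is displaceable in $M\x T^*T^k$ for some $k$.
\item[(ii)] $\est(K)<\infty$.
\item[(iii)] $c(K)<\infty$.
\item[(iv)] There are $R>0$ and $H\in C_c^\infty(M,[0,R])$ with $H|_K=R$ and $c(H)<R$.
\end{itemize}}

\medskip
Under an index condition ordinary homology is enough. A starshaped domain in $\R^{2n}$ is {\em dynamically convex} if all closed Reeb orbits on its boundary have Conley--Zehnder index at least $n+1$.\\[-1.5ex]

\noindent\textbf{Corollary A2.}
{\em If $W\subset\R^{2n}$ is a dynamically convex starshaped domain with nondegenerate boundary, then $c_\Z(W)\leq\est(W)\leq46\,c_\Z(W)$.}\\[-1.5ex]

There are also consequences in which no capacity appears. In the following one the sets may be linked in any way, and the constant is independent of their number.\\[-1.5ex]

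\noindent\textbf{Corollary A3.}
{\em If $K_1,\dots,K_l$ are pairwise disjoint compact subsets of a flat symplectic manifold, then $\est(K_1\cup\dots\cup K_l)\leq46\sum_i\est(K_i)$.}\\[-1.5ex]

The relative version of Theorem A holds in all cotangent bundles. Let $B$ be a closed connected manifold and let $X\subset T^*B$ be compact. We define $c(B,X)$ by the same formula as $c(K)$, with $U$ a neighborhood of $X$ and with the spectral number of the Lagrangian $\phi_H(B)$.\\[-1.5ex]

\noindent\textbf{Theorem B.}
{\em For every compact $X\subset T^*B$ one has $c(B,X)\leq\est(B,X)\leq46\,c(B,X)$.}\\[-1.5ex]

It is a known principle that a loop of Hamiltonian diffeomorphisms which is positive along $K$ can be suspended to a displacement of $K\x S^1$; see \cite{EP}, and \cite{ElP} for positive loops in general. We apply it to loops of generating functions. The condition $c(H)<R$ says that a certain map to a sphere extends, and we use the extension to close up the flow of $H$ to such a loop. A further construction then makes the resulting displacement cheap in Hofer's norm. Stable homotopy has been used with generating functions by Kragh \cite{Kra}, and the general finite dimensional framework is developed in \cite{EG}.

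The dimension $m$ in Theorem A depends on $K$, and we do not know whether $Y=S^1$ suffices. We also do not obtain a converse for general Liouville manifolds, where our use of global generating functions is not available.

\section{Proof of the results}

\subsection{Convention and Notations.}
\begin{itemize}
\item Hamiltonian vector fields are given by $i_{X_F}\om=dF$, and $\phi_F^t$ is the flow. The Hofer norm is $\|F\|=\int_0^1(\max F_t-\min F_t)\,dt$.
\item On $T^*B$ we use $dp\wedge dq$, so the flow of a function $f$ on $B$ adds $t\,df$ to the momentum. We lift $\phi_H^t$ to $T^*B\x\R$ by letting the last coordinate move with speed $H_t-\langle p,\p_pH_t\rangle$.
\item If only the motion of a compact set matters, we make a Hamiltonian compactly supported by multiplying it with a function with values in $[0,1]$ that equals $1$ near the trace of this set.
\item For a function $S$ on a product $B\x P$, a point $(z,\xi)$ is {\em fiber critical} if $\p_\xi S(z,\xi)=0$. Its {\em image} is $(z,\p_zS(z,\xi))\in T^*B$. A diffeomorphism of $B\x P$ is {\em fibered} if it preserves $z$. Composing $S$ with such a map does not change the set of images.
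\end{itemize}

\subsection{Generating functions and the capacity}\label{sec:gf}\quad\\[-1.5ex]

Let $B$ be closed and connected and let $E=E_+\oplus E_-$ be a Euclidean space. A {\em generating function} is a smooth function $S:B\x E\to\R$ such that $\p_\xi S$ is transverse to zero and $S$ equals $Q(\xi)=|\xi_+|^2-|\xi_-|^2$ outside a compact set. It generates the Legendrian formed by the points $(z,\p_zS,S)$ with $(z,\xi)$ fiber critical. All our Legendrians $L\subset T^*B\x\R$ are images of the zero section $B$ under lifted Hamiltonian isotopies, and we use the same letter for the projection to $T^*B$. We need two classical facts.
\begin{itemize}
\item[(G1)] (\cite{Sik,Che,The}) For every such $L$ and every $H\in C_c^\infty([0,1]\x T^*B)$ there is a smooth family $S_t$ of generating functions of $\phi_H^t(L)$, equal to $Q$ outside a fixed compact set. At each fiber critical point, $\p_tS_t$ equals the value of $H_t$ at the image. If $L=B$, one can take $S_0=Q$.
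\item[(G2)] (\cite{Vit2,The}) Two generating functions of $L$ differ by a fibered diffeomorphism after adding nondegenerate quadratic forms in new variables.
\end{itemize}
By adding a positive form in new variables and cutting off $S_t-Q$ slowly in these variables, we can make $\dim E_+$ in (G1) as large as we wish without changing $E_-$.

Put $j=\dim E_+$ and $S^{\geq a}=\{S\geq a\}$. For large $b$ the pair $(B\x E,S^{\geq b})$ is homotopy equivalent to $B\x(D^j,S^{j-1})$. With $\pi_s^*$ denoting stable cohomotopy, we define
$$
c(L):=\inf\big\{a\,\big|\,\pi_s^*(B\x E,S^{\geq a})\to\pi_s^*(B\x E,S^{\geq b})\text{ is onto for large }b\big\}.
$$
Adding a quadratic form in new variables suspends both pairs, so by (G2) this number depends only on $L$. Using integral cohomology instead gives $c_\Z(L)$, which by Poincar\'e duality is Viterbo's spectral number of the fundamental class, with coefficients twisted by the orientations of $B$.

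The target group is a free $\pi_s^*(B)$-module of rank one. It is generated by the coboundary of the class of
$$
u:S^{\geq b}\to S^{j-1},\qquad u(z,\xi)=\xi_+/|\xi_+|.
$$
Thus surjectivity means that the stable class of $u$ extends over $S^{\geq a}$. This shows $c(B)=0$ and $c_\Z\leq c$. It also shows
\begin{equation}\label{eq:product}
c(L\x Y)=c(L),
\end{equation}
since an extension can be pulled back to $B\x Y\x E$, or restricted from there to $B\x\{y\}\x E$. The capacity in Theorem B is
$$
c(B,X):=\inf_{U\supset X}\ \sup\{c(\phi_H(B))\,|\,H\in C_c^\infty([0,1]\x U)\}.
$$

Now let $M=V/\Lambda$ be flat. As a manifold, $M=T^k\x\R^l$. We regard it as an open subset of $B=T^k\x S^l$ by stereographic projection, with $B=M$ if $l=0$. For $p\in V^*$ define $p^\sharp\in V$ by $\om(p^\sharp,\cdot)=p$, and put
$$
x_\pm:T^*M\to M,\qquad x_\pm(z,p)=z\pm\tfrac12p^\sharp.
$$
For $H\in C_c^\infty([0,1]\x M)$, Hamilton's equations for $H\circ x_+$ read $\dot p^\sharp=X_H(x_+)$ and $\dot z=\frac12X_H(x_+)$. Hence its flow fixes $x_-$ and moves $x_+$ by $\phi_H^t$. Let $\widehat H$ be the Hamiltonian on $T^*B$ obtained by cutting off $H\circ x_+$ where $|p|$ is large. We always do this so far out that the Legendrians under consideration are not affected. The spectral number used in Section 1 is
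$$
c(H):=c(\phi_{\widehat H}(B)),
$$
and $c_\Z(H)$ is defined likewise.

The following lemma says that only the speed of a family at its fiber critical points matters.

\begin{Lem}\label{lem:gauge}
Let $S_t:B\x P\to\R$, $t\in[t_0,t_1]$, be a smooth family with $\p_tS_t$ supported in a fixed compact set. Let $m_-\leq0\leq m_+$ be continuous functions of $t$ such that $m_-\leq\p_tS_t\leq m_+$ at all fiber critical points. Then for every $\eps>0$ there is a compactly supported fibered isotopy $\psi_t$ with $\psi_{t_0}=\mathrm{id}$ and
$$
m_--\eps\leq\p_t(S_t\circ\psi_t)\leq m_++\eps\quad\text{everywhere}.
$$
\end{Lem}

\begin{proof}
The set of $(t,z,\xi)$ at which $\p_tS_t\notin(m_--\eps,m_++\eps)$ is compact and contains no fiber critical point. Choose a function $\kappa$ with values in $[0,1]$ which equals $1$ on this set and has compact support away from the fiber critical points. Let $\psi_t$ be the flow of $-\kappa\,\p_tS_t\,\nabla_\xi S_t/|\nabla_\xi S_t|^2$. Then $\p_t(S_t\circ\psi_t)=((1-\kappa)\p_tS_t)\circ\psi_t$.
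\end{proof}

The next lemma gives the form in which we shall use the spectral number.

\begin{Lem}\label{lem:map}
Let $S$ generate $L$, with $j\geq\dim B+\dim E_-+4$, and let $a>\max\{c(L),0\}$ be a regular value of $S$. Then there is a smooth map $\nu:B\x E\to E_+$ which equals $\xi_+$ outside a compact set and has no zeros in $S^{\geq a}$.
\end{Lem}

\begin{proof}
We have $\dim(B\x E)\leq2(j-1)-2$. By the Freudenthal suspension theorem, stable and ordinary homotopy classes of maps to $S^{j-1}$ agree on $S^{\geq a}$ and on $S^{\geq b}$. So there is a map $\nu_0:S^{\geq a}\to S^{j-1}$ whose restriction to $S^{\geq b}$ is homotopic to $u$.

Take $\rho$ large and put $T=\{Q\geq a,\,|\xi|\geq\rho\}\subset S^{\geq a}$. For large $b$ the inclusion $S^{\geq b}\subset T$ is a homotopy equivalence. By homotopy extension we may therefore assume that $\nu_0=\xi_+/|\xi_+|$ on $T$. Multiply $\nu_0$ by a positive function equal to $|\xi_+|$ on $T$, and extend the result by $\xi_+$ to $\{|\xi|\geq\rho\}$. Finally extend it to $B\x E$ by Tietze's theorem and smooth it.
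\end{proof}

\subsection{The lower bounds}\label{sec:lower}\quad\\[-1.5ex]

Here we follow Viterbo's argument \cite{Vit2}. Suppose that $H_t\leq m(t)$ on $\phi_H^t(L)\cap B$, where $m\geq0$ is continuous. The family $S_t$ from (G1) then satisfies $\p_tS_t\leq m(t)$ at its critical points. We apply Lemma \ref{lem:gauge} with a point as base and $B\x E$ as fiber. This gives $S_1\circ\psi_1\leq S_0+\int m+\eps$, and comparing superlevel sets we get
\begin{equation}\label{eq:speed}
c(\phi_H(L))\leq c(L)+\int_0^1m(t)\,dt.
\end{equation}

Let $F$ be a compactly supported Hamiltonian on $T^*B\x T^*Y$, and let $H$ be one on $T^*B$, pulled back to the product. Put $L_{t,r}=\phi_H^t\phi_F^r(L\x Y)$ and assume that
\begin{equation}\label{eq:hyp}
H_t=0\quad\text{on }L_{t,1}\cap(B\x Y)\quad\text{for all }t.
\end{equation}
We apply \eqref{eq:speed} along the path $L_{0,0}\to L_{0,1}\to L_{1,1}\to L_{1,0}$. The three steps raise $c$ by at most $\int\max F_r\,dr$, by at most $0$, and by at most $-\int\min F_r\,dr$. With \eqref{eq:product} this yields
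\begin{equation}\label{eq:lower}
c(\phi_H(L))\leq c(L)+\|F\|.
\end{equation}

If $\phi_F(B\x Y)$ misses $X\x Y$, it misses $U\x Y$ for some neighborhood $U$ of $X$. Then \eqref{eq:hyp} holds for $L=B$ and every $H$ supported in $U$. Hence $c(B,X)\leq\est(B,X)$.

In the flat case, suppose that $\phi_F$ displaces $K\x Y$. It then displaces $U\x Y$ for some neighborhood $U$ of $K$. Let $H$ be supported in $U$ and let $H'$ be supported outside $U$. Take $L=\phi_{\widehat{H'}}(B)$ and lift $H$ and $F$ by $x_+$. A point $(x,y)$ of $L_{t,1}\cap(M\x Y)$ satisfies
$$
\big((\phi_H^t)^{-1}(x),y\big)=\phi_F\big(\phi_{H'}(x),y_0\big)\quad\text{for some }y_0\in Y.
$$
This is impossible for $x\in U$. So \eqref{eq:hyp} holds, and \eqref{eq:lower} gives
\begin{equation}\label{eq:lower flat}
c(H+H')\leq c(H')+\|F\|.
\end{equation}
Taking $H'=0$ we obtain $c(K)\leq\est(K)$.

\subsection{A loop of generating functions}\quad\\[-1.5ex]

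This is the main step in the proof of the upper bounds.

\begin{Prop}\label{prop:loop}
Let $R>0$ and let $H\in C_c^\infty(T^*B,[0,R])$ satisfy $c(\phi_H(B))<R$. For every $R'>R$ there are a nondegenerate quadratic form $Q_0$ on a vector space $E'$ and a function $g\in C_c^\infty(B\x S^1\x E')$ with $|g|\leq R'$ which have the following property. With $S^1\x E'$ regarded as the fiber, the image of every fiber critical point of $Q_0+g$ lies in
$$
\{H<R\}\cap\bigcup_{t\in[0,1]}\phi_H^t(B).
$$
\end{Prop}

\begin{proof}
{\em Step 1: An inequality.} Take $S_t$ as in (G1), with $S_0=Q$ and with $j$ large. Fix $a$ with $\max\{c(\phi_H(B)),0\}<a<R$, and let $\eps>0$ be small. By Lemma \ref{lem:gauge} we may assume that $\p_tS_t\geq-\eps$ everywhere, so that $S_t\leq S_1+\eps$. By Lemma \ref{lem:map} there is a map $\nu=\xi_++\eta$, with $\eta$ compactly supported, such that $S_1+\eps<a$ at all zeros of $\nu$. Then for large $C\geq2$ and small $\delta\in(0,\frac12)$,
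\begin{equation}\label{eq:first}
S_t-a<C|\nu|^2-\delta|\xi|^2\quad\text{on }B\x E\text{ for all }t\in[0,1].
\end{equation}
Indeed, this is clear where $S_t=Q$ and $\nu=\xi_+$. On the remaining compact set it is achieved by choosing first $C$ and then $\delta$.

Let $E'=E\oplus E_+$, with points $\zeta=(\xi,\lambda)$. Choose $\beta\in C_c^\infty(E_+,[0,1])$ such that $|\nabla\beta|\max|\eta|<1$ and such that $\beta(\lambda)=1$ whenever $|\lambda|\leq\max_{\Supp\eta}|\nu|$. For $t,\tau\in[0,1]$ we put
$$
A_{t,\tau}:=S_t-2C\,|\lambda-\xi_+-\tau\beta(\lambda)\eta|^2,
$$
and we define two quadratic forms on $E'$ by
$$
Q_0:=A_{0,0}=Q-2C|\lambda-\xi_+|^2,\qquad Q_1:=2C|\lambda|^2-\delta|\xi|^2.
$$
We have $2|\lambda|^2+2|\lambda-\xi_+-\beta\eta|^2\geq|\nu|^2$. Where $\beta\eta=\eta$ this follows from the triangle inequality, and elsewhere $|\lambda|\geq|\nu|$. Hence \eqref{eq:first} gives
\begin{equation}\label{eq:key}
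A_{t,1}-a<Q_1\quad\text{on }B\x E'\text{ for all }t\in[0,1].
\end{equation}
In the same way $Q_0\leq Q_1$. The form $Q_0$ is positive definite on $\{\lambda=\xi_+,\,\xi_-=0\}$, and $Q_1$ is negative definite on the complementary subspace $\{\lambda=0\}$. Therefore all the forms $Q_\sigma:=(1-\sigma)Q_0+\sigma Q_1$, $\sigma\in[0,1]$, have both properties, and they are nondegenerate.

\smallskip
{\em Step 2: The loop.} Let $\theta\mapsto(\tau(\theta),\sigma(\theta))$, $\theta\in S^1$, be a smooth loop which runs once counterclockwise around the boundary of $[0,1]^2$, with nonzero speed away from the corners. Choose $\mu:S^1\to\R$ with $\mu'>0$ outside a closed arc that is mapped into the interior of the bottom edge $\{\sigma=0\}$. After multiplying $\mu$ by a small positive constant, we have $|\mu|\leq\eps$ and
\begin{equation}\label{eq:mu}
(R-a)\tau'+\mu'>0\quad\text{along the bottom edge}.
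\end{equation}
For $r\in[0,1]$ we define $G_r:B\x S^1\x E'\to\R$ by
$$
G_r:=(1-\sigma)\big(A_{r\tau,\tau}-a\tau\big)+\sigma Q_1+\mu.
$$

There are no fiber critical points over three of the edges. Over the edge $\tau=1$ we have $\p_\theta G_r=\sigma'(Q_1-A_{r,1}+a)+\mu'>0$ by \eqref{eq:key}. Over the edge $\sigma=1$ we have $\p_\theta G_r=\mu'>0$. Over the edge $\tau=0$ we have $G_r=Q_\sigma+\mu$, so $\p_\zeta G_r=0$ forces $\zeta=0$, and there $\p_\theta G_r=\mu'>0$.

Consider a fiber critical point over the bottom edge. By the choice of $\beta$, the map $\lambda\mapsto\lambda-\tau\beta(\lambda)\eta$ has invertible derivative. So $\p_\lambda G_r=0$ implies $\lambda-\xi_+-\tau\beta\eta=0$, and the square in $A_{r\tau,\tau}$ contributes nothing to $G_r$ or to its first derivatives. Thus $(z,\xi)$ is fiber critical for $S_{r\tau}$ and has the same image, which lies on $\phi_H^{r\tau}(B)$. With $H$ evaluated at this image, (G1) gives
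$$
(rH-a)\tau'+\mu'=0,\qquad \p_rG_r=\tau H,\qquad G_r=S_{r\tau}-a\tau+\mu.
$$
We draw three conclusions.
\begin{itemize}
\item[(a)] For $r=1$ the image lies in $\{H<R\}$, by \eqref{eq:mu}.
\item[(b)] $0\leq\p_rG_r\leq R$ at all fiber critical points.
\item[(c)] All fiber critical values of $G_0$ lie in $[-a-\eps,\eps]$, because $S_0=Q$.
\end{itemize}

\smallskip
{\em Step 3: The size of the loop.} The difference $G_r-Q_\sigma$ and its $\zeta$-gradient are bounded. Choose linear isomorphisms $\ell_\sigma$ of $E'$, depending smoothly on $\sigma$, with $Q_\sigma\circ\ell_\sigma=Q_0$. We substitute $\ell_{\sigma(\theta)}\zeta$ for $\zeta$ in $G_r$. Then we multiply $G_r-Q_0$ by $\chi(\zeta/\rho)$, where $\chi$ is a cut-off function equal to $1$ on the unit ball. For large $\rho$ the gradient of $Q_0$ dominates on $\{|\zeta|\geq\rho\}$, so there are no fiber critical points in that region. Hence we may assume that $G_r=Q_0+g_r$, with $g_r$ supported in a fixed compact set, and that (a)--(c) still hold.

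Next we contract $G_0$ by scaling. For $s\in[s_0,1]$ put
$$
G^s(z,\theta,\zeta):=s^2G_0(z,\theta,\zeta/s)=Q_0(\zeta)+s^2g_0(z,\theta,\zeta/s),
$$
where $s_0>0$ is so small that $|G^{s_0}-Q_0|\leq\eps$. At a fiber critical point, $\p_sG^s$ is $2s$ times a fiber critical value of $G_0$. We apply Lemma \ref{lem:gauge} to $G^s$ using (c), and to $G_r$ using (b). This gives compactly supported fibered diffeomorphisms $\psi$ and $\psi'$ with
$$
-a-2\eps\leq G_0\circ\psi-G^{s_0}\leq2\eps,\qquad-\eps\leq G_1\circ\psi'-G_0\leq R+\eps.
$$
So $g:=G_1\circ\psi'\circ\psi-Q_0$ has compact support and satisfies $|g|\leq R+4\eps$. By (a) it has the required property.
\end{proof}

\subsection{From Lagrangian planes to closed manifolds}\quad\\[-1.5ex]

Proposition \ref{prop:loop} will give a disjunction after multiplying by a pair of transverse Lagrangian planes. Such a pair appears at each critical point of a Morse function on $Y$. However, the disjoining Hamiltonian may have a very large support, while the oscillation of the Morse function is part of the energy. We get around this by using one more variable and a Morse function whose valley bends away from the support.

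\begin{Lem}\label{lem:close}
Let $X_0,X_1$ be compact subsets of a symplectic manifold $M'$, and let $P_0,P_1$ be transverse Lagrangian subspaces of $\R^{2N}$. Suppose that $F\in C_c^\infty(M'\x\R^{2N})$ is autonomous and that
\begin{equation}\label{eq:planes}
\phi_F(X_0\x P_0)\cap(X_1\x P_1)=\emptyset.
\end{equation}
Then $e(X_0\x T^N,X_1\x T^N)<\infty$ and $e(X_0\x S^{N+1},X_1\x S^{N+1})\leq46\max|F|$.
\end{Lem}

\begin{proof}
All pairs of transverse Lagrangian subspaces are linearly symplectomorphic. So we may identify $\R^{2N}$ with $T^*\R^N$, with coordinates $(y,p)$, in such a way that $P_1=\{p=0\}$ and $P_0=\gr dq$ for any given nondegenerate quadratic form $q$.

For the first claim, let $f$ be a large multiple of a Morse function on $T^N$. Its critical points have disjoint Morse charts $\{|y|<\rho\}$, in which $f=\mathrm{const}+\sum\pm y_i^2$, with $\rho$ as large as we like. We can therefore place a copy of $F$ over each chart. Apply first $\phi_f$ and then the time one maps of these copies. Over the charts the image of $X_0\x T^N$ misses $X_1\x T^N$ by \eqref{eq:planes}, and elsewhere it does so because $df\neq0$.

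For the second claim we rescale the symplectic form so that $|F|\leq1$. Take $P_0=\{p=y\}$. The linear symplectic maps $(y,p)\mapsto(ky+(k^{-1}-k)p,\,k^{-1}p)$ preserve $P_0$ and $P_1$. Taking $k$ large, we may assume that
$$
\Supp F\subset\{|p|<\tfrac12,\ |y|<\rho\}\quad\text{for some }\rho>4.
$$
We choose three smooth functions.
\begin{itemize}
\item $h:\R^N\to[0,\infty)$ is radial and proper, has no critical point except $0$, equals $|y|^2/2$ for $|y|\leq4$, and satisfies $h<9$ for $|y|\leq\rho$.
\item $\gamma:[0,\infty)\to[0,3]$ equals $0$ on $[0,1]$, equals $3$ on $[8,\infty)$, and satisfies $|\gamma'|\leq\frac12$.
\item $\chi:\R\to[0,1]$ is supported in $(-2,2)$, satisfies $\chi(0)=1$, and satisfies $|\chi'(w)|<\min\{1,|w|\}$ for $w\neq0$.
\end{itemize}
On $\R^N\x\R$ put
$$
f(y,w):=h(y)+\tfrac12\big(w-\gamma(h(y))\big)^2.
$$
The only critical point of $f$ is the origin. The set $D=\{f\leq22\}$ is a smooth ball, and its interior contains $\{|y|\leq\rho,\,|w|\leq2\}$. Hence $F':=\chi(w)F$ is a Hamiltonian on $M'\x T^*D$ which vanishes over a neighborhood of $\p D$. Its time one map preserves $w$, acts by $\phi_F^{\chi(w)}$ on $M'\x T^*\R^N$, and adds $\chi'(w)F$ to the momentum $p_w$. We claim that
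\begin{equation}\label{eq:disc}
\phi_{F'}(X_0\x\gr df)\cap(X_1\x D)=\emptyset.
\end{equation}

Suppose that a point of $X_0\x\gr df$ is sent to $X_1\x D$. Its initial momenta are
$$
p_w=w-\gamma(h),\qquad p=\big(1-p_w\gamma'(h)\big)\nabla h.
$$
If the point lies outside $\Supp F'$, it does not move, so $df=0$ and $y=p=0$, $w=0$. If it lies in $\Supp F'$, then $|w|<2$ and $|p|<\frac12$. Since the final value of $p_w$ is zero, $|p_w|\leq|\chi'(w)|\leq1$. Thus $\gamma(h)=w-p_w<3$, which gives $h<8$ and $\nabla h=y$. It follows that $|y|\leq2|p|<1$. Hence $\gamma(h)=\gamma'(h)=0$, so that $p=y$ and $p_w=w$. Now $|w|\leq|\chi'(w)|$ forces $w=0$. In both cases $p=y$ and $\chi(w)=1$, which contradicts \eqref{eq:planes}. This proves \eqref{eq:disc}.

The same argument, started from $P_0=\{p=-y\}$, gives a Hamiltonian $F''$ which satisfies \eqref{eq:disc} with $-f$ in place of $f$. We use the same $\rho$ for both. Regard $S^{N+1}$ as the double of $D$, glued with $f$ as collar coordinate, and extend $f$ to the second half by $44-f$. Apply $\phi_f$, and then the time one map of the Hamiltonian which is $F'$ over the first half and $F''$ over the second. This moves $X_0\x S^{N+1}$ off $X_1\x S^{N+1}$ with energy at most $44+2$.
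\end{proof}

\subsection{Proof of Theorems A and B}\quad\\[-1.5ex]

The lower bounds were proved in Section \ref{sec:lower}. We begin with the upper bound in Theorem B. Let $c(B,X)<R<R'$. By the definition of $c(B,X)$, there is $H\in C_c^\infty(T^*B,[0,R])$ with $H|_X=R$ and $c(\phi_H(B))<R$. Take $Q_0$ and $g$ from Proposition \ref{prop:loop}, and view $g$ as a Hamiltonian on $T^*(B\x S^1\x E')$. Its time one map sends $B\x S^1\x\gr dQ_0$ to the graph of $d(Q_0+g)$. This graph misses $X\x S^1\x E'$, since an intersection point would be a fiber critical point with image in $X$. Only a compact part of $B\x S^1\x\gr dQ_0$ lies over $\Supp g$, so we can cut off $g$ in the momenta. Lemma \ref{lem:close}, applied to $X_0=B\x S^1$ and $X_1=X\x S^1$, gives $\est(B,X)\leq46R'$. Theorem B follows.

For Theorem A let $M=V/\Lambda$ and $c(K)<R<R'$. There is $H\in C_c^\infty(M,[0,R])$ with $H|_K=R$ and $c(H)<R$, and from now on we use only the existence of such an $H$. We apply Proposition \ref{prop:loop} to $\widehat H$. It gives $Q_0$ and $g$ with $|g|\leq R'$ such that
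\begin{equation}\label{eq:avoid}
z+\tfrac12(\p_zg)^\sharp\notin K\quad\text{at every fiber critical point of $Q_0+g$ with }z\in M.
\end{equation}

To turn $g$ into a Hamiltonian acting on $M$, we use an auxiliary factor which makes the coordinates of $z$ Poisson commute. Equip $V\x V$ with the symplectic form
$$
\Omega\big((v_1,v_2),(v_1',v_2')\big)=\om(v_1,v_2')+\om(v_2,v_1').
$$
On $M\x(V\x V)\x T^*(S^1\x E')$, with points $(x,v_1,v_2,\theta,\zeta,p_\theta,p_\zeta)$, consider
$$
F:=g(z,\theta,\zeta),\qquad z:=x+v_1-\tfrac12v_2\in M.
$$
With $k:=(\p_zg)^\sharp$, Hamilton's equations are
$$
\dot x=k,\quad\dot v_1=-\tfrac12k,\quad\dot v_2=k,\quad\dot\theta=0,\quad\dot\zeta=0,\quad\dot p_\theta=\p_\theta g,\quad\dot p_\zeta=\p_\zeta g.
$$
They imply $\dot z=0$, so all velocities are constant along trajectories. In $(V\x V)\x T^*E'$ we take the transverse Lagrangian subspaces
$$
P_0=\{v_2=0\}\x\gr dQ_0,\qquad P_1=\{v_1=0\}\x E'.
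$$
Suppose that a trajectory runs from $K\x S^1\x P_0$ to $K\x S^1\x P_1$ in time one. The conditions on $p_\theta$ and $p_\zeta$ say that $(z,\theta,\zeta)$ is fiber critical for $Q_0+g$. The conditions on $v_1$ and $v_2$ give $v_1(1)=0$ and $v_2(1)=k$, whence $x(1)=z+\frac12k$. Since $x(1)\in K$, this contradicts \eqref{eq:avoid}. So \eqref{eq:planes} holds with $M'=M\x T^*S^1$ and $X_0=X_1=K\x S^1$.

It remains to make the support of $F$ compact. Both $F$ and $dF$ are bounded in the flat metric. Multiply $F$ by $\chi(\cdot/\rho)$, where $\chi$ is a cut-off function of all noncompact linear coordinates. The resulting vector fields are bounded uniformly in $\rho\geq1$. Consider a time one trajectory of such a field from $K\x S^1\x P_0$ to $K\x S^1\x P_1$. At its initial point we have $x\in K$, $v_2=0$ and $p_\theta=0$. Moreover $v_1$ and $p_\zeta=dQ_0(\zeta)$ are uniformly bounded there, since they vanish at time one. Hence the trajectory stays in a compact set independent of $\rho$. For large $\rho$ it is then a trajectory of $F$, which we have excluded.

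Lemma \ref{lem:close} now shows that $K\x S^1\x S^{N+1}$ has displacement energy at most $46R'$. Letting $R'$ tend to $c(K)$ completes the proof.\hfill$\square$

\subsection{Proof of Corollary A1}\quad\\[-1.5ex]

Clearly (i) implies (ii). The lower bound in Theorem A shows that (ii) implies (iii), and (iii) implies (iv) by the definition of $c(K)$. Given (iv), the preceding proof produces a compactly supported $F$ which satisfies \eqref{eq:planes} with $X_0=X_1=K\x S^1$. The first claim of Lemma \ref{lem:close} then gives (i).\hfill$\square$

\subsection{Proof of Corollary A2}\quad\\[-1.5ex]

By Theorem A it is enough to show that $c(W)\leq c_\Z(W)$. Let $\varrho$ be the function, homogeneous of degree two, with $W=\{\varrho\leq1\}$. The sets $U=\{\varrho<1+\eps\}$ form a neighborhood basis of $W$. By \eqref{eq:speed} and its analogue for $c_\Z$, both spectral numbers are monotone in $H$. So it suffices to prove $c(H)\leq c_\Z(H)$ for a cofinal family of Hamiltonians supported in $U$.

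We use the standard family. Start with a nonnegative decreasing function of $\varrho$, and perturb it so that it has a single nondegenerate maximum with small Hessian and so that each circle of nonconstant one-periodic orbits splits into two nondegenerate orbits. These are all the orbits of positive action. The maximum has Conley--Zehnder index $\mu_{CZ}=n$. The two orbits coming from a Reeb orbit of index $i$ have indices in $\{i-1,i,i+1\}$. By dynamical convexity, every orbit of positive action has $\mu_{CZ}\geq n$.

Let $S$ be a generating function of $\phi_{\widehat H}(B)$. The Morse index of a critical point of $S$ is $\dim E_-+n+\mu_{CZ}$, see \cite{Vit1}. Hence, for a regular value $a>0$, the set $S^{\geq a}$ is obtained from $S^{\geq b}$, up to homotopy, by attaching cells of dimension $j+n-\mu_{CZ}\leq j$. The only obstruction to extending $u:S^{\geq b}\to S^{j-1}$ over such cells is the coboundary of $u^*[S^{j-1}]$ in $H^j(S^{\geq a},S^{\geq b};\Z)$. It vanishes when $a>c_\Z(H)$. Since $c_\Z(H)\geq0$, we conclude that $c(H)\leq c_\Z(H)$.\hfill$\square$

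\subsection{Proof of Corollary A3}\quad\\[-1.5ex]

Suppose that $\phi_{F_i}$ displaces $K_i\x Y_i$ for each $i$. Choose pairwise disjoint neighborhoods $U_i$ of $K_i$ such that $\phi_{F_i}$ displaces $U_i\x Y_i$. Every Hamiltonian $H$ supported in $\bigcup_iU_i$ is a sum of Hamiltonians $H_i$ supported in $U_i$. Applying \eqref{eq:lower flat} once for each $i$ gives $c(H)\leq\sum_i\|F_i\|$. Hence $c(\bigcup_iK_i)\leq\sum_i\est(K_i)$, and Theorem A completes the proof.\hfill$\square$

\end{document}
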